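\documentclass[11pt,letterpaper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exs}[thm]{Examples}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm d}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\step}[2]{\par\medskip\noindent\underline{Step #1:} #2\par\smallskip\noindent}

\begin{document}

\title[A Hartogs theorem for Poisson structures]{Holomorphic curves in open symplectic leaves and a Hartogs theorem for Poisson structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

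\begin{abstract}
This paper concerns the open symplectic leaves of closed Poisson manifolds. We show that they carry almost complex structures for which holomorphic curves of bounded area cannot escape to the degeneracy locus. No assumption is made on the singularities of the Poisson structure. It follows that a Poisson structure on $\RR^{2n}$, $n\geq2$, which is standard outside a compact set is non-degenerate everywhere. We also obtain global obstructions and rigidity results for coisotropic embeddings of Dirac manifolds in closed Poisson manifolds. The regularity threshold is sharp: these results hold in class $C^{1,1}$ and fail in class $C^{1,\gamma}$ for every $\gamma<1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Two classical results describe what a hypersurface knows about the symplectic manifold around it. By Gotay's theorem \cite{gotay}, the pullback of the symplectic form determines a neighborhood of the hypersurface. By theorems of Gromov and McDuff \cite{gromov,mcduff90,mcduff91}, it can determine much more: a compact symplectic four-manifold with the round sphere as convex boundary is a blow-up of the ball.

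The first result has a counterpart in Poisson geometry. Cattaneo and Zambon \cite{cz} determined which Dirac manifolds embed coisotropically in a Poisson manifold, and Geudens \cite{geudens} showed that the Dirac structure determines the saturation of such a submanifold near the submanifold. A counterpart of the second result looks unlikely, because a Poisson structure is free to degenerate. On $\RR^2$ every bivector field is Poisson, so one can change the standard structure at will inside a disc. In all dimensions, Cavalcanti and M\u{a}rcu\c{t} \cite{cm} showed that a symplectic form can be cut off, as a Poisson structure, along any convex or cosymplectic boundary. In particular, the standard structure on a ball can be cut off on the outside. Can it also be cut off on the inside?

To apply Gromov's methods to such questions, one needs holomorphic curves in a symplectic leaf to stay in a compact set. This is known when the geometry of the leaf at infinity is known. Leaves of closed regular Poisson manifolds have bounded geometry, see \cite{pv,gnt} for holomorphic curves in symplectic foliations, and open leaves of log-symplectic manifolds have cylindrical ends \cite{alboresi}. For a general Poisson structure there is no local model along the degeneracy locus. The purpose of this paper is to show that for open leaves no model is needed. The following structure is enough.

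\medskip
\textbf{Definition.} A \textbf{barrier} on a symplectic manifold $(X,\omega)$ is a smooth function $f:X\to\RR$ such that
\begin{enumerate}[i)]
\item the set $\{f\geq c\}$ is compact for every $c\in\RR$,
\item for some $c_0\in\RR$, there are an immersion $\iota:\{f<c_0\}\to\RR^k$ and a Lipschitz map $V:\RR^k\to\RR^k$ with $\dd\iota(X_f)=V\circ\iota$.
\end{enumerate}

\medskip
In Section \ref{sec:barriers} we observe that every open leaf of a closed Poisson manifold has a barrier, namely the logarithm of the Pfaffian. Its Hamiltonian vector field is, up to sign, the modular vector field, which extends across the degeneracy locus. The main result of Section \ref{sec:confinement} is that a barrier stops holomorphic curves.

\medskip
\textbf{Theorem A.} \emph{Let $(X,\omega)$ be an open leaf of a closed Poisson manifold, or any symplectic manifold with a barrier. Let $K\subset X$ be compact and let $E>0$. Every compatible almost complex structure can be changed away from $K$ into a compatible $J$ with the following property. The $J$-curves of area at most $E$ that meet $K$, and whose boundary lies in $K$, are all contained in one compact subset of $X$.}

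\medskip
A Lipschitz vector field has no short closed orbits \cite{yorke}. We stretch $J$ along all level sets of $f$ at once, which forces a curve to follow closed orbits of $X_f$, so that it pays a definite amount of area for each unit by which $f$ decreases. The link between holomorphic spheres and closed orbits goes back to Hofer and Viterbo \cite{hv}, and this way of stretching was used by Fish and Hofer \cite{fh} to find closed orbits. Here it is used in the opposite direction.

In Section \ref{sec:hartogs} we answer the question above. As in Hartogs' theorem in complex analysis, the lowest dimension is an exception.

\medskip
\textbf{Theorem B.} \emph{Let $n\geq2$. A Poisson structure on $\RR^{2n}$ which is standard outside a compact set is non-degenerate everywhere. The same holds on every connected manifold obtained from $\RR^{2n}$ by replacing a ball with a compact manifold, for Poisson structures that are standard outside the replaced part.}

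\medskip
So no singularity of any kind can be created inside a Darboux ball. In Section \ref{sec:cases} we give two complements: an a priori bound for the Pfaffian on $\RR^{2n}$, and a Poisson version of McDuff's theorem on symplectic spheres in four-manifolds.

In Section \ref{sec:coiso} we return to coisotropic embeddings. A contact form $\alpha$ on $Y$ defines a Dirac structure $\mathrm{Gr}(\dd\alpha)$, whose coisotropic embeddings of minimal dimension exist and are unique near $Y$ \cite{gotay,cz,geudens}. The local model is $(Y\times(-\delta,\delta),\dd(e^t\alpha))$, and we call $t<0$ the \emph{inner side} of $Y$. Globally, the situation is as follows.

\medskip
\textbf{Theorem C.} \emph{Let $\alpha$ be a contact form on a closed connected manifold $Y$ of dimension $2n-1\geq3$. Assume that $(Y,\mathrm{Gr}(\dd\alpha))$ is embedded coisotropically in a closed connected Poisson manifold $(M,\pi)$ of dimension $2n$.
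\begin{enumerate}
\item If $(Y,\ker\alpha)$ is the standard contact sphere, or a planar contact three-manifold, then $Y$ separates $M$, and $\pi$ is non-degenerate on the whole component on its inner side.
\item The contact structure $\ker\alpha$ is not overtwisted.
\end{enumerate}}

\medskip
For symplectic $M$, statements of this type are due to Gromov, Eliashberg, Etnyre and Albers--Bramham--Wendl \cite{gromov,el90,etnyre,abw}, see also \cite{bem}. One consequence of Theorem C is that, in dimension at least four, there is no connected sum of symplectic manifolds in the category of Poisson manifolds. In Section \ref{sec:regularity} we find the exact regularity at which this rigidity sets in.

\medskip
\textbf{Theorem D.} \emph{Consider Poisson structures that are smooth where they are non-degenerate. Theorems A, B and C hold for those of class $C^{1,1}$. Theorems B and C fail for structures that are of class $C^{1,\gamma}$ for all $\gamma<1$. In the latter class, every closed connected contact manifold of dimension at least five has a Poisson filling which degenerates at only one point.}

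\medskip
Our results concern open leaves only; see Examples \ref{exs}. Theorem A is proved directly, using only the monotonicity lemma. Its applications use genus zero Gromov--Witten theory, in a form stated in Section \ref{sec:hartogs}. In dimensions $4$ and $6$ classical transversality suffices, while in higher dimensions we rely on the virtual fundamental class.

\medskip
\noindent\emph{Terminology and notation.} Everything is smooth until Section \ref{sec:regularity}, and contact structures are cooriented. An \emph{open leaf} of $(M,\pi)$ is a connected component of the set where $\pi$ is non-degenerate. Its symplectic form $\omega$ satisfies $\omega(X_g,\cdot)=\dd g$, where $X_g=\pi^\sharp(\dd g)$. A \emph{$J$-curve} is a $J$-holomorphic map $u:S\to X$ with connected image, where $S$ is a compact Riemann surface, possibly disconnected and with boundary, and $u$ is non-constant on each component. This includes nodal curves, once their constant components are discarded. The \emph{area} of $u$ is $\int_Su^*\omega$.

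\section{Barriers on open leaves}\label{sec:barriers}

Let $(M,\pi)$ be a Poisson manifold of dimension $2n$, and let $\mu$ be a positive density on $M$. The modular vector field \cite{weinstein} is the derivation
\[
V_\mu(g)=\mathrm{div}_\mu(X_g),\qquad g\in C^\infty(M).
\]
In coordinates, it is linear in $\pi$ and its first derivatives. We denote by $|\Pf_\mu\pi|=\langle|\pi^n/n!|,\mu\rangle$ the absolute value of the Pfaffian. This is a continuous function on $M$, whose zero set is the degeneracy locus of $\pi$.

\begin{lemma}\label{modular}
On the non-degenerate locus, the function $f=\log|\Pf_\mu\pi|$ satisfies $X_f=-V_\mu$. If $M$ is closed, then $f$ is a barrier on every open leaf.
\end{lemma}
\begin{proof}
On the non-degenerate locus we have $\mu=e^f|\omega^n/n!|$. Hamiltonian vector fields preserve $\omega^n$, so that
\[
V_\mu(g)=X_g(f)=-X_f(g).
\]
Assume that $M$ is closed. Then $\{|\Pf_\mu\pi|\geq e^c\}$ is a compact subset of the non-degenerate locus. An open leaf is closed in that locus, which gives i). For ii), embed $M$ in some $\RR^k$ and extend $-V_\mu$ to a Lipschitz map $\RR^k\to\RR^k$.
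\end{proof}

The only consequence of the Lipschitz condition that we need is the following version of Yorke's bound on periods \cite{yorke}, for approximate orbits.

\begin{lemma}\label{loops}
Let $V:\RR^k\to\RR^k$ have Lipschitz constant $\Lambda>0$, and let $\gamma:\RR/\tau\ZZ\to\RR^k$ be a smooth loop with $0<\tau\leq1/(2\Lambda)$. Then
\[
\int_0^\tau|V(\gamma)|\,\dd t\leq3\int_0^\tau|\gamma'-V(\gamma)|\,\dd t.
\]
\end{lemma}
\begin{proof}Put $w=V\circ\gamma$, $P=\int|w|$ and $Q=\int|\gamma'-w|$. The length of $\gamma$ is at most $P+Q$, so any two values of $w$ differ by at most $\Lambda(P+Q)$. Since $\int\gamma'=0$, we also have $|\int w|\leq Q$. Hence for all $t$,
\[
\tau|w(t)|\leq Q+\tau\Lambda(P+Q)\leq Q+\tfrac12(P+Q).
\]
Averaging over $t$ gives $P\leq3Q$.
\end{proof}

\begin{exs}\label{exs}
\begin{enumerate}[i)]
\item For $\pi=x\partial_x\wedge\partial_y$ we have $f=\log|x|$, whose level sets are the slices of the usual cylindrical ends.
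\item Consider a convex end $(Y\times[1,\infty),\dd(e^t\alpha))$ with $Y$ closed. The function $f=-e^t$ has compact superlevel sets, and $X_f$ is the Reeb vector field. Condition ii) holds with $\iota(y,t)=(y,t)$, for any embedding of $Y$ in a Euclidean space.
\item On a surface with a barrier, Lemma \ref{loops} bounds the periods of $X_f$ on low regular level sets from below. So every end has infinite area. The two-dimensional nilpotent orbits in $\mathfrak{sl}_2(\RR)^*$ have an end of finite area at the origin. This shows that leaves which are not open need not have a barrier.
\end{enumerate}
\end{exs}

\section{Confinement of holomorphic curves}\label{sec:confinement}

In this section we prove Theorem A. The main point is a lower bound for the area of a curve that crosses a band of regular level sets. The bound depends on the band only through its width and the Lipschitz constant, however complicated the level sets are.

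\begin{prop}\label{crossing}
Let $f$ be a smooth function on $(X,\omega)$, and let $I=[a,b]$ be an interval of regular values such that $N=f^{-1}(I)$ is compact. Assume that $\dd\iota(X_f)=V\circ\iota$ for an immersion $\iota:N\to\RR^k$ and a map $V$ with Lipschitz constant $\Lambda>0$. Put $T=1/(2\Lambda)$, and fix $E>0$ and $\kappa<T(b-a)/6$.

Then there is a compatible complex structure $J_N$ on $TX|_N$ with the following property. If $J$ is a compatible extension of $J_N$ to $X$, and $u:S\to X$ is a $J$-curve of area at most $E$ with $u(\partial S)\cap N=\emptyset$ and $I\subset f(u(S))$, then
\[
\int_{u^{-1}(N)}u^*\omega\geq\kappa.
\]
\end{prop}
\begin{proof}
We may assume that $N\neq\emptyset$. The proof has four steps. The positive constants $C_0,C_1,C_2$ and $m,r,\delta,\eta$ below depend neither on $u$ nor on the stretching parameter $\varepsilon$.

\step{1}{The stretched almost complex structure.}
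Put $Z=-X_f$, choose a one-form $\lambda$ on $N$ with $\lambda(Z)=1$, and define $Z'$ by $\omega(Z',\cdot)=\lambda$. Then
\[
\dd f(Z')=\omega(Z',Z)=1,\qquad\lambda(Z')=0,\qquad\dd f(Z)=0.
\]
The subbundle $\xi=\ker\dd f\cap\ker\lambda$ is the symplectic orthogonal of $\mathrm{Span}\{Z',Z\}$. Hence
\[
\omega=\dd f\wedge\lambda+\omega_\xi,
\]
where $\omega_\xi$ agrees with $\omega$ on $\xi$ and has $Z,Z'$ in its kernel. Fix a compatible complex structure $J_\xi$ on $\xi$, with metric $g_\xi=\omega_\xi(\cdot,J_\xi\cdot)$. The flow of $Z'$ identifies $N$ with $I\times\Sigma$, where $\Sigma=f^{-1}(a)$. Under this identification $Z'=\partial_f$, and $Z,\lambda,\xi,J_\xi,g_\xi$ become families of objects on $\Sigma$, depending smoothly on $f\in I$.

For $\varepsilon\in(0,1]$, set $s=f/\varepsilon$, so that $\partial_s=\varepsilon Z'$. Define
\[
J_\varepsilon\partial_s=Z,\qquad J_\varepsilon Z=-\partial_s,\qquad J_\varepsilon|_\xi=J_\xi,\qquad g_\varepsilon=\dd s^2+\lambda^2+g_\xi.
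\]
Then $J_\varepsilon$ is compatible with $\omega$, and $\lambda\circ J_\varepsilon=\dd s$. For a $J_\varepsilon$-holomorphic map $u$, the forms $u^*(\dd s\wedge\lambda)$ and $u^*\omega_\xi$ are non-negative. Their sum is the $g_\varepsilon$-area form, whereas
\begin{equation}\label{split}
u^*\omega=\varepsilon\,u^*(\dd s\wedge\lambda)+u^*\omega_\xi.
\end{equation}

The coefficients of $J_\varepsilon$, $g_\varepsilon$ and $\lambda$ depend on $s$ only through $\varepsilon s\in I$. So on bands of unit $s$-length they range over a $C^\infty$-precompact family, independently of $\varepsilon$ and of the position of the band. This has two consequences. First, there is $C_1$ such that $|u^*\dd\lambda|$ is at most $C_1$ times the $g_\varepsilon$-area form. Second, the monotonicity lemma \cite[\S4.3]{sikorav} holds with uniform constants. So there are $r,\delta>0$ with $6rC_1\leq1$ and with the following property:
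\begin{equation}\label{monotone}
\parbox{0.85\textwidth}{if $[c,c+2r]\subset I/\varepsilon$ and a curve without boundary in $N$ meets $\{s=c+r\}$, then its part in $\{c\leq s\leq c+2r\}$ has $g_\varepsilon$-area at least $\delta$.}
\end{equation}

\step{2}{The level curves of $u$ are approximate orbits.}
Let $u$ be as in the statement, with $J_N=J_\varepsilon$. Put $h=s\circ u$ on $u^{-1}(N)$, and denote by $j$ the complex structure of $S$. We have $u^*\lambda=-\dd h\circ j$. So if $c$ is a regular value of $h$ in the interior of $I/\varepsilon$, then $u^*\lambda$ vanishes nowhere on the closed one-manifold $\Gamma_c=h^{-1}(c)$. We parametrize each component of $\Gamma_c$ so that $\dd t=u^*\lambda$. Then
\[
\dd u(\partial_t)=Z+e,\qquad e\in\xi.
\]
Evaluating on the pair $(-j\partial_t,\partial_t)$ shows that $u^*\omega_\xi=|e|^2\,u^*(\dd s\wedge\lambda)$ along $\Gamma_c$. Define
\[
\ell(c)=\int_{\Gamma_c}\dd t,\qquad p(c)=\int_{\Gamma_c}|e|^2\,\dd t.
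\]
By Sard's theorem and Fubini's theorem, every interval $\Delta\subset I/\varepsilon$ satisfies
\begin{equation}\label{coarea}
\int_\Delta\ell(c)\,\dd c=\int_{h^{-1}(\Delta)}u^*(\dd s\wedge\lambda),\qquad
\int_\Delta p(c)\,\dd c\leq q(\Delta):=\int_{h^{-1}(\Delta)}u^*\omega_\xi.
\end{equation}

Call a regular value $c$ \emph{thin} if all components of $\Gamma_c$ have period at most $T$. Thus $\ell(c)>T$ for the regular values that are not thin. Let $m>0$ be the minimum of $|V\circ\iota|$ on $N$, and choose $C_0$ such that $|\dd\iota(v)|\leq C_0|v|$ for $v\in\xi$. For a component of period $\tau\leq T$, apply Lemma \ref{loops} to its image under $\iota\circ u$ and to the vector field $-V$. This gives
\[
m\tau\leq3C_0\int|e|\,\dd t\leq3C_0\sqrt\tau\Big(\int|e|^2\,\dd t\Big)^{1/2}.
\]
Squaring, dividing by $\tau$ and summing over the components, we obtain with $C_2=(3C_0/m)^2$ that
\begin{equation}\label{thin}
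\ell(c)\leq C_2\,p(c)\qquad\text{if $c$ is thin.}
\end{equation}

\step{3}{Put $\eta=\delta/(12C_2+3)$. If the endpoints of $\Delta=[c,c+3r]$ are regular values of $h$ in the interior of $I/\varepsilon$, and $q(\Delta)\leq\eta$, then $\int_\Delta\ell\geq Tr/2$.}
It is enough to show that the thin values in $[c+2r,c+3r]$ have measure at most $r/2$. Suppose that they do not. By \eqref{coarea}, one of them, say $c'$, satisfies $p(c')\leq2\eta/r$. Then $\ell(c')\leq2C_2\eta/r$ by \eqref{thin}.

Let $A$ be the $g_\varepsilon$-area of $u$ on $R=h^{-1}([c,c'])$. Stokes' theorem, applied to $(h-c)u^*\lambda$, gives
\[
\int_Ru^*(\dd s\wedge\lambda)=(c'-c)\,\ell(c')-\int_R(h-c)\,u^*\dd\lambda\leq3r\ell(c')+3rC_1A\leq6C_2\eta+\tfrac12A.
\]
Adding $\int_Ru^*\omega_\xi\leq\eta$, we get $A\leq(12C_2+2)\eta<\delta$. On the other hand, $h$ takes the value $c+r$, because $I\subset f(u(S))$. So $A\geq\delta$ by \eqref{monotone}, which is a contradiction.

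\step{4}{Summing over the band.}
The interior of $I/\varepsilon$ contains at least $(b-a)/(3r\varepsilon)-2$ consecutive intervals of length $3r$. After a small translation, all their endpoints are regular values of $h$. By \eqref{split}, at most $E/\eta$ of these intervals have $q(\Delta)>\eta$. Applying Step 3 to the others, and using \eqref{split} and \eqref{coarea}, we find
\[
\int_{u^{-1}(N)}u^*\omega\geq\varepsilon\Big(\frac{b-a}{3r\varepsilon}-2-\frac E\eta\Big)\frac{Tr}2=\frac{T(b-a)}6-\varepsilon\Big(2+\frac E\eta\Big)\frac{Tr}2.
\]
The right hand side does not depend on $u$, and it exceeds $\kappa$ for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{modular}, we may assume that $X$ has a barrier $f$. Let $c_0,\iota,V$ be as in the definition, and let $T$ be as in Proposition \ref{crossing}. Choose $c_1<c_0$ such that $f>c_1$ on $K$. Since $f$ is proper, its regular values form an open set of full measure. So $(-\infty,c_1)$ contains finitely many disjoint compact intervals $I_i$ of regular values with
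\[
\sum_iT|I_i|/6>E.
\]
Choose $\kappa_i<T|I_i|/6$ with $\sum\kappa_i>E$. Compatible complex structures on a symplectic vector space form a contractible space. Hence there is a compatible $J$ which is the given structure on $\{f\geq c_1\}$, and which is the structure provided by Proposition \ref{crossing} on each band $f^{-1}(I_i)$.

Let $c_2$ be the smallest point of $\bigcup I_i$, and let $u$ be a $J$-curve as in the theorem. If $u$ meets $\{f\leq c_2\}$, then $f\circ u$ takes all values in all the intervals $I_i$, because the image of $u$ is connected. The area of $u$ is then at least $\sum\kappa_i>E$, which is impossible. So $u$ lies in the compact set $\{f\geq c_2\}$.
\end{proof}

\begin{remark}\label{perturb}
The conclusion survives the perturbations that are needed for transversality. Let $K'$ be a compact neighborhood of $\{f\geq c_2\}$. Applying the theorem again, with $K'$ in place of $K$, we add a second family of bands outside $K'$. These confine the curves of every compatible $J'$ that agrees with $J$ outside $K'$. If $J'$ is also $C^\infty$-close to $J$, then Gromov compactness shows that its stable genus zero curves of area at most $E$ that meet $K$ lie in the interior of $K'$.
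\end{remark}

\section{The Hartogs theorem}\label{sec:hartogs}

We now show that a leaf which contains enough holomorphic spheres has no ends. We use the following facts from Gromov--Witten theory.

\medskip
\noindent\textbf{(GW)} \emph{Let $J$ be a compatible almost complex structure on a $2n$-dimensional symplectic manifold $X$. Let $A\in H_2(X;\ZZ)$ and $k\geq1$ satisfy $n+c_1(A)+k-3=nk$. Assume that all stable genus zero $J$-holomorphic maps of class $A$ lie in a compact subset of $X$. Then the moduli space $\overline{\mathcal M}_{0,k}(A,J)$ is compact, and the evaluation map $\ev$ takes its virtual fundamental class to a class in $H_{2nk}(X^k;\QQ)$. The local degree of this class at $x\in X^k$ is zero if $\ev^{-1}(x)$ is empty. It is $\pm1$ if $\ev^{-1}(x)$ is a single embedded regular sphere at which $\ev$ is a local diffeomorphism.}

\medskip
See \cite{fo,pardon}. These references work with closed $X$, but the construction takes place in an arbitrarily small neighborhood of the curves, and compactness of $X$ serves only to make the moduli space compact. It is used for open manifolds in this way in \cite{mclean}. If $n\leq3$ then $X$ is semipositive, and below one can instead perturb $J$ as in Remark \ref{perturb} and use the evaluation pseudocycle of \cite[\S6.6]{ms}.

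The next proof is the degree argument of Gromov and McDuff \cite{gromov,mcduff91}, with Theorem A supplying compactness.

\begin{prop}\label{compact}
Let $(X,\omega)$ be a connected symplectic manifold of dimension $2n\geq4$ with a barrier. Then $X$ is compact in each of the following cases.
\begin{enumerate}[a)]
\item $X$ contains a copy of a neighborhood of a hyperplane $H\subset\CP^n$, with a multiple of the Fubini--Study form.
\item $n=2$, and $X$ contains an embedded symplectic sphere $F$ with $F\cdot F=0$, such that $F\cdot B\neq0$ for some $B\in H_2(X;\ZZ)$.
\end{enumerate}
In case a), let $J$ be any compatible almost complex structure that is standard near $H$. Then every point of $X$ lies on a $J$-curve which meets $H$ and whose area is that of a line in $H$.
\end{prop}
\begin{proof}
\step{1}{The moduli spaces are compact.}
In case a), let $A$ be the class of a line in $H$ and put $k=2$. Then $A\cdot H=1$ and $c_1(A)=n+1$. Let $K$ be a compact neighborhood of $H$, and start with a compatible structure that is standard near $H$.

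In case b), let $A=[F]$ and $k=1$. A neighborhood of $F$ is a product $S^2\times D^2$, so $c_1(A)=2$. Let $K$ be a compact set containing a neighborhood of $F$ and a cycle representing $B$. Start with a compatible structure that is a product near $F$.

In both cases $n+c_1(A)+k-3=nk$. Moreover, every curve of class $A$ meets $K$, for homological reasons. Theorem A with $E=\omega(A)$ gives a structure $J$ to which (GW) applies.

\step{2}{One fiber of the evaluation map is a single regular curve.}
In case a), take distinct points $x_1,x_2\in H$, and consider a stable map in $\ev^{-1}(x_1,x_2)$. A non-constant component inside $H$ has intersection number with $H$ equal to its degree. For any other non-constant component, this number is at least the number of points where it meets $H$. The total is $1$, so exactly one non-constant component meets $H$. It passes through $x_1$ and $x_2$, so it lies in $H$, and it is the line through these points. This line already has area $\omega(A)$. Hence there are no other non-constant components, and there are no constant ones either, by stability and because $x_1\neq x_2$. The line is regular, since $J$ is integrable near it and $TX$ restricts to $\mathcal O(2)\oplus\mathcal O(1)^{n-1}$. The nearby curves are lines in $\CP^n$, so $\ev$ is a local diffeomorphism there.

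In case b), take $x\in F$ and a stable map in $\ev^{-1}(x)$. All non-constant components have non-negative intersection number with $F$, and the total is $0$. So a non-constant component through $x$ covers $F$. Comparing areas, we see that the stable map is $F$ itself. It is regular, since $TX|_F=\mathcal O(2)\oplus\mathcal O$. The nearby curves are the spheres $S^2\times\{z\}$, so $\ev$ is again a local diffeomorphism.

\step{3}{Conclusion.}
The manifold $X^k$ is connected and oriented, so the local degree of a class in $H_{2nk}(X^k;\QQ)$ is the same at all points. By Step 2 it is non-zero. Hence $\ev$ is surjective, and $X$ is compact. Knowing this, we can apply (GW) and Step 2 to every compatible $J$ that is standard near $H$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $(M,\pi)$ be as in the statement, with $\pi$ standard on $\{|x|\geq R\}$. Choose $R'>R$. The standard open ball of radius $R'$ is the complement of a hyperplane $H$ in $\CP^n$, for a suitable multiple of the Fubini--Study form. So we can replace the region $\{|x|\geq R'\}$ of $M$ by $H$, and we obtain a closed connected Poisson manifold $\widehat M$.

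Let $X\subset\widehat M$ be the open leaf containing $H$. It has a barrier by Lemma \ref{modular}, so it is compact by Proposition \ref{compact}. Being open and closed, it is all of $\widehat M$.
\end{proof}

\section{Some particular cases}\label{sec:cases}

\subsection{Poisson structures on Euclidean space}
For $M=\RR^{2n}$, the proof gives a bound for the Pfaffian in terms of the second derivatives of $\pi$. We take $\mu$ to be Lebesgue measure, so that the components of $V_\mu$ are $\pm\sum_j\partial_j\pi^{ij}$.

\begin{cor}\label{harnack}
Let $n\geq2$, and let $\pi$ be a Poisson structure on $\RR^{2n}$ that is standard outside the ball of radius $R$. If $\Lambda>0$ is a Lipschitz constant for $V_\mu$, then
\[
e^{-40\Lambda R^2}\leq|\Pf_\mu\pi|\leq e^{40\Lambda R^2}.
\]
If $n=2$, then $\pi$ is isomorphic to the standard structure.
\end{cor}
\begin{proof}
By Theorem B, the function $f=\log|\Pf_\mu\pi|$ is smooth. It vanishes outside the ball, so it extends by zero to $\widehat M$. The area $E$ of a line in $H$ is the area of a disc of radius $R'$. Choose $R'$ so close to $R$ that $12E\leq40R^2$.

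Suppose that $|f(x)|>12\Lambda E=6E/T$. Then we can choose disjoint compact intervals of regular values, strictly between $0$ and $f(x)$, of total length greater than $6E/T$. The corresponding bands lie in the ball. Choose $J$ standard near $H$, and on the bands as in the proof of Theorem A. By Proposition \ref{compact}, a $J$-curve of area $E$ joins $x$ to $H$. It crosses all the bands, so its area exceeds $E$. This contradiction proves the bound.

The last statement follows from Theorem B and Gromov's theorem that a symplectic form on $\RR^4$ which is standard at infinity is standard \cite{gromov}.
\end{proof}

\subsection{Spheres in Poisson four-manifolds}
McDuff showed that a closed connected symplectic four-manifold containing a symplectic sphere of positive self-intersection is rational, that is, a blow-up of $\CP^2$ or $S^2\times S^2$ \cite{mcduff90}. It is enough to assume non-degeneracy along the sphere.

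\begin{cor}[Poisson version of McDuff's theorem]
Let $(M,\pi)$ be a closed connected Poisson four-manifold. If an open leaf contains an embedded symplectic sphere of positive self-intersection, then $\pi$ is non-degenerate everywhere and $M$ is rational.
\end{cor}
\begin{proof}
Let $d\geq1$ be the self-intersection number. Perform small symplectic blow-ups at $d$ points of the sphere. The proper transform $F$ is a symplectic sphere with $F\cdot F=0$, and it meets an exceptional sphere once. By Lemma \ref{modular} and Proposition \ref{compact} b), the leaf containing $F$ is compact. So the blown-up manifold is symplectic, hence so is $M$, and McDuff's theorem applies.
\end{proof}

Self-intersection zero is not enough, as shown by the product of a symplectic sphere with a closed Poisson surface that is non-degenerate only on a proper open subset.

\section{Coisotropic embeddings in closed Poisson manifolds}\label{sec:coiso}

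We now prove Theorem C. Since the Dirac structure induced on $Y$ is the graph of a two-form, $TY$ is contained in the image of $\pi^\sharp$. The rank of $\pi$ is even, so $\pi$ is non-degenerate along $Y$. By \cite{gotay}, or \cite[Prop.~5.1]{geudens}, a neighborhood of $Y$ is isomorphic to $(Y\times(-\delta,\delta),\dd(e^t\alpha))$. The saturation of $Y$ is therefore an open leaf.

We use the following results on symplectic cobordisms.
\begin{itemize}
\item If $(Y,\ker\alpha)$ is a planar contact three-manifold, then there is a compact symplectic manifold $C$ with concave boundary $(Y,\dd\alpha)$ which contains a symplectic sphere of self-intersection zero. This is \cite[Thms.~1.1 and 1.3]{el04} for a planar open book, the sphere being a capped page. Overtwisted three-manifolds are planar \cite{etnyre}.
\item Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure \cite{bem}.
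\item Let $C$ be a compact connected cobordism of dimension at least six, with contact structures on its boundary and an almost complex structure inducing their homotopy classes. If $\partial_-C$ is non-empty and overtwisted and $\partial_+C\neq\emptyset$, then $C$ is a Liouville cobordism between these contact structures \cite[Thm.~1.1]{em}.
\end{itemize}

\begin{proof}[Proof of Theorem C]
\step{1}{Unrolling the inner side of $Y$.}
We follow the device used in \cite{abw} for non-separating hypersurfaces. Cut $M$ along $Y$. The result $M'$ has a convex boundary component $Y_+$, coming from $t\leq0$, and a concave one $Y_-$. Take copies $M'_0,M'_1,\ldots$ of $M'$, and glue $Y_-\subset M'_j$ to $Y_+\subset M'_{j+1}$. We get a Poisson manifold $W$ with convex boundary $Y$, and a local Poisson diffeomorphism $\mathrm{pr}:W\to M$. Let $U\subset W$ be the open leaf containing $\partial W$.

Choose a function $\chi:M'\to[0,1]$ that equals $1$ near $Y_+$ and is supported in the collar of $Y_+$. Setting $\theta=\chi-j$ on $M'_j$ defines a smooth function on $W$, whose differential is the pullback of a one-form on $M$. Consider on $U$ the function
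\[
f=\theta+\log|\Pf_\mu\pi|\circ\mathrm{pr}.
\]
Each set $\{f\geq c\}$ meets finitely many copies $M'_j$ and stays away from the degeneracy locus, so it is compact. By Lemma \ref{modular}, $X_f$ is $\mathrm{pr}$-related to a vector field defined on all of $M$. So condition ii) in the definition of a barrier holds, with $\iota$ the composition of $\mathrm{pr}$ and an embedding of $M$. Consequently, if $C$ is a compact connected symplectic manifold with concave boundary $(Y,\dd\alpha)$, then any extension of $f$ is a barrier on $X=U\cup_YC$.

\step{2}{Proof of (1).}
If $(Y,\ker\alpha)$ is the standard sphere, then $(Y,\alpha)$ is a star-shaped hypersurface in a large ball of $\RR^{2n}$. Let $C$ be its exterior in the compactification $\CP^n$ of that ball. Then Proposition \ref{compact} a) applies to $X$.

If $Y$ is planar, take $C$ as in the first item above, with its sphere $F$. Since $\omega$ is exact on $\partial C$ and $\omega(F)>0$, the class of $F$ does not come from $H_2(\partial C;\QQ)$. It is therefore non-zero in $H_2(C,\partial C;\QQ)$, and by duality there is $B\in H_2(C;\ZZ)$ with $F\cdot B\neq0$. So Proposition \ref{compact} b) applies to $X$.

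In both cases $U$ is compact, hence it is a connected component of $W$. If $Y$ did not separate $M$, then $W$ would be connected and non-compact. So $Y$ separates $M$, and $U$ is the component on its inner side.

\step{3}{Proof of (2).}
Assume that $\ker\alpha$ is overtwisted. If $n=2$, then $Y$ is planar, and by (1) it has a symplectic filling. This is impossible \cite{gromov,el90}.

Let $n\geq3$. Remove an open ball from the interior of $Y\times[0,1]$, and view the result $C_0$ as a cobordism from $Y\times\{0\}$ to $Y'\sqcup S^{2n-1}$, where $Y'=Y\times\{1\}$. Give $S^{2n-1}$ the standard contact structure inducing its boundary orientation. The cobordism deformation retracts onto the union of $Y\times\{0\}$, the sphere and an arc joining them. Hence it has an almost complex structure inducing the given contact structures on $Y\times\{0\}$ and on $S^{2n-1}$. Choose a contact structure on $Y'$ in the induced homotopy class. By \cite{em}, $C_0$ is then a Liouville cobordism. After rescaling it and adding a piece of the symplectization, the contact form on its concave boundary is $\alpha$.

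Form a symplectic manifold $X$ by gluing $U$ to $C_0$ along $Y$, closing $S^{2n-1}$ with a neighborhood of $H\subset\CP^n$ as in Step 2, and attaching a convex end $Y'\times[0,\infty)$. Step 1 and Examples \ref{exs} ii) together give a barrier on $X$. Indeed, the two immersions can be placed at positive distance from each other, and both vector fields are bounded. But $X$ is connected and non-compact, which contradicts Proposition \ref{compact} a).
\end{proof}

By a \textbf{Poisson filling} we mean a compact connected Poisson manifold which is non-degenerate along its boundary, and whose boundary is convex of contact type.

\begin{cor}\label{fillings}
Consider a Poisson filling of dimension at least four. No boundary component is overtwisted. If one boundary component is a standard sphere or a planar three-manifold, then the filling is symplectic and its boundary is connected.
\end{cor}
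\begin{proof}
We close up the filling as in \cite{cm}. Attach a convex end $\partial\times[0,\infty)$. On it, the Poisson structure is $e^{-t}$ times a translation invariant bivector field. In the coordinate $x=1/t$, it extends to $x=0$ and vanishes there to infinite order. So it extends by zero to the double, which is a closed connected Poisson manifold. If the filling has several boundary components, then none of them separates the double. Now apply Theorem C.
\end{proof}

\begin{cor}
Let $M_1,M_2$ be symplectic manifolds of dimension $2n\geq4$, and form $M_1\#M_2$ by removing a Darboux ball from each and inserting a neck $S^{2n-1}\times[0,1]$. The two symplectic structures do not extend to a Poisson structure on $M_1\#M_2$.
\end{cor}
\begin{proof}
The neck would be a Poisson filling of two standard spheres.
\end{proof}

\section{Poisson structures of low regularity}\label{sec:regularity}

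The Jacobi identity makes sense for bivector fields of class $C^1$. In this section we consider such Poisson structures, assuming that they are smooth where they are non-degenerate. We first show that just below $C^{1,1}$, a concave cone point is an admissible singularity.

\begin{lemma}\label{cone}
Let $\beta$ be any contact form on $S^{2n-1}$, and write $\RR^{2n}\setminus\{0\}=S^{2n-1}\times(0,\infty)$ with radial coordinate $r$. Let $\rho(r)$ be a smooth function with $\rho'>0$, such that $\rho=1/\log(1/r)$ for small $r$. Then the inverse of the symplectic form $\dd(\rho\beta)$ extends by zero to a Poisson structure on $\RR^{2n}$, which is of class $C^{1,\gamma}$ for all $\gamma<1$.
\end{lemma}
\begin{proof}
Let $R_\beta$ be the Reeb vector field, and let $\pi_\beta$ be the bivector field inverse to $\dd\beta$ on $\ker\beta$. For small $r$, the inverse of $\dd(\rho\beta)$ is
\[
\pm\frac1{r\rho'}\,r\partial_r\wedge R_\beta+\frac1\rho\,\pi_\beta=\pm(\log r)^2\,r\partial_r\wedge R_\beta-(\log r)\,\pi_\beta.
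\]
The bivector fields $r\partial_r\wedge R_\beta$ and $\pi_\beta$ are invariant under dilations, so their Euclidean coefficients are homogeneous of degree two. Hence the $k$-th derivatives of the coefficients above are $O(r^{2-k}\log^2r)$. This gives the stated regularity, and the Jacobi identity holds at the origin by continuity.
\end{proof}

\begin{proof}[Proof of Theorem D]
If $\pi$ is of class $C^{1,1}$, then $V_\mu$ is locally Lipschitz. This is the only property of $\pi$ along its degeneracy locus that we used, apart from continuity of the Pfaffian. So Theorems A, B and C hold in this class.

Next, apply Lemma \ref{cone} to the standard contact form, with $\rho$ chosen such that $\dd(\rho\beta)$ is the standard symplectic form for large $r$. We get a Poisson structure on $\RR^{2n}$ which is standard at infinity and vanishes at the origin. So Theorem B fails in the lower regularity class.

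Finally, let $Y$ be a closed connected contact manifold of dimension $2n-1\geq5$. The complex bordism groups vanish in odd dimensions \cite{milnor}, so $Y$ bounds a compact connected stably complex manifold $W$. Remove an open ball from $W$. The complement $C$ is obtained from a collar of $Y$ by attaching handles of index at most $2n-1$. Since the map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected, $C$ has an almost complex structure inducing the given one along $Y$. Choose an overtwisted contact structure on the boundary of the removed ball, in the induced homotopy class \cite{bem}. By \cite{em}, $C$ is a Liouville cobordism from this sphere to $Y$. Put the ball back, with the Poisson structure of Lemma \ref{cone}. This gives the required filling.

Taking $Y$ overtwisted and doubling as in Corollary \ref{fillings}, we see that Theorem C fails as well. In dimension four, one can use Lemma \ref{cone} directly with an overtwisted form $\beta$.
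\end{proof}

\end{document}
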